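\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}

\begin{document}

\title{Small nested subset sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite family of vectors with sum zero in the unit ball of a $d$-dimensional normed space. Ambrus, B\'ar\'any and Grinberg showed that $V$ has a subfamily of every size whose sum has norm at most $\lceil d/2\rceil$. We prove that in a subspace of $\ell_p^N$, where $2\le p\le d^{1-\eps}$ and $N$ is arbitrary, the subfamilies can be chosen to form a chain, with sums of norm $O(\sqrt{pd/\eps})$. The order $\sqrt{pd}$ is best possible. It follows that the Steinitz constant of $\ell_p^d$ is $\Theta(\sqrt d)$ for every fixed $p\in[2,\infty)$, and that the Steinitz constant of the max norm is $O(\sqrt{d\log d})$. The earlier bound for the max norm was of order $d$.
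\end{abstract}

\subjclass[2020]{52A40, 46B07, 11K38}
\keywords{Vector sums, Steinitz constant, discrepancy, normed spaces.}

\maketitle

\section{Definitions, notation, results}

Let $B$ be the unit ball of a norm $\|.\|$ on $\R^d$, and let $B_p^d$ be that of $\ell_p^d$. Sets of vectors are finite and may contain repetitions. We write $\#U$ for the size of $U$ and $s(U)$ for its sum. The letters $c,C$ and all implied constants stand for positive absolute constants. Logarithms are natural.

\medskip
The \emph{Steinitz constant} $S(B)$ is the least number such that every $V\subset B$ with $s(V)=0$ has an ordering whose partial sums all have norm at most $S(B)$. Grinberg and Sevastyanov \cite{GS} proved that $S(B)\le d$. Ambrus, B\'ar\'any and Grinberg \cite{ABG} studied the least number $T(B)$ such that every such $V$ contains, for each $k\le\#V$, a $k$-element subset whose sum has norm at most $T(B)$. Thus $T(B)\le S(B)$, and $S(B)$ is what $T(B)$ becomes when the subsets have to be nested. Their main theorem is $T(B)\le\lceil d/2\rceil$, with equality for some norms. They also showed that $T(B_2^d)$ and $T(B_\infty^d)$ have order $\sqrt d$, and they recorded the conjecture that the same holds for $S(B_2^d)$ and $S(B_\infty^d)$.

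\medskip
The Euclidean case is now understood. The value of $T(B_2^d)$ is given by Pinasco \cite{Pin}, using a lemma of Tinarrage, and $S(B_2^d)=O(\sqrt d)$ was proved in a preprint of OpenAI \cite{OAI}. Comparison with the Euclidean norm then gives the right order $d^{1/p}$ of $S(B_p^d)$ for $1\le p\le2$, but only $O(d^{1-1/p})$ for $p>2$. In the max norm, a set of $n\ge2$ vectors has an ordering with partial sums $O(\sqrt{d\log n})$ by Banaszczyk's theorem \cite{Ban}, and $O(\sqrt d)$ if $n=O(d)$ by Spencer's \cite{Spe}. As far as we know, no bound $S(B_\infty^d)=o(d)$ has been proved. See \cite{Hol} for recent work on the related problems for signed sums.

\medskip
Our main result gives nested subsets, with a bound that depends neither on the number of vectors nor on the number $N$ of coordinates.

\begin{theorem}\label{main}
Let $0<\eps<1$ and $2\le p\le d^{1-\eps}$, and let $B$ be the unit ball of a $d$-dimensional subspace of $\ell_p^N$. Every $V\subset B$ with $s(V)=0$ has an ordering $v_1,\dots,v_n$ such that
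\[
\max_{k\le n}\Big\|\sum_{i=1}^k v_i\Big\|\le C\sqrt{pd/\eps}.
\]
That is, $S(B)\le C\sqrt{pd/\eps}$.
\end{theorem}

The order $\sqrt{pd}$ cannot be lowered, even without nesting.

\begin{theorem}\label{lower}
For $2\le p\le d$, some $d$-dimensional subspace of $\ell_p^{2^d}$ has a unit ball $B$ with $T(B)\ge c\sqrt{pd}$.
\end{theorem}

Theorem~\ref{main} has the following consequences for specific norms. In both, $d\ge2$.

\begin{theorem}\label{poly}
If $B\subset\R^d$ is a symmetric polytope with at most $2N$ facets and $\log N\le d^{1-\eps}$, then $S(B)\le C\sqrt{d\log N/\eps}$. If $6d\le N\le 2^d$, some symmetric polytope with at most $2N$ facets has $T(B)\ge c\sqrt{d\log(N/d)}$.
\end{theorem}

So for fixed $\eps$ and $d^{1+\eps}\le N\le\exp(d^{1-\eps})$, the largest Steinitz constant of such a polytope has order $\sqrt{d\log N}$.

\begin{theorem}\label{ellp}
For $2\le p\le\infty$,
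\[
\tfrac13\sqrt d\le T(B_p^d)\le S(B_p^d)\le C\sqrt{d\min\{p,\log d\}}.
\]
In particular, $S(B_\infty^d)=O(\sqrt{d\log d})$.
\end{theorem}

\noindent
{\bf Remark 1.} The order of $S(B_p^d)$ in $d$ is thus determined for every fixed finite $p$. We do not prove the conjecture $S(B_\infty^d)=O(\sqrt d)$: a factor $\sqrt{\log d}$ remains. Our argument treats the cube in the same way as a polytope with $2d^2$ facets, for which this factor can be necessary. We also do not know whether the dependence on $\eps$ in Theorem~\ref{main} can be removed.

\medskip
We rely on three known results. In each of them the vectors sum to zero.

\medskip\noindent
{\bf Fact 1} (\cite{GS}). Vectors in the unit ball of a $D$-dimensional normed space can be ordered so that all partial sums have norm at most $D$.

\medskip\noindent
{\bf Fact 2} (\cite{OAI}). Vectors in $B_2^r$ can be ordered so that all partial sums lie in $C\sqrt r\,B_2^r$.

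\medskip\noindent
{\bf Fact 3} (\cite{Ban}, \cite{Cho}). If $Y\subset\R^r$ is a symmetric convex body of standard Gaussian measure at least $1-\frac1{2n}$, then $n$ vectors in $B_2^r$ can be ordered so that all partial sums lie in $5Y$.

\medskip
Banaszczyk's theorem provides, for any given order, signs that keep the signed partial sums in $5Y$. Fact 3 follows by Chobanyan's argument. Start with an order that minimizes the largest $Y$-norm $\rho$ of a partial sum. List the vectors with sign $+$, and then those with sign $-$ backwards. This shows that $\rho\le(\rho+5)/2$.

\section{Proof of Theorem~\ref{main}}\label{secmain}

We give each vector a time in $[0,1]$ and order $V$ by time. The vectors are sorted into classes, and class $m$ is placed on the time scale $q^{-m}$, where $q$ is a power of $d$. Until a vector is placed, we think of it as being added continuously, at a rate that may be perturbed slightly. These perturbations cancel the error made by class $m$ in all but $r_m$ significant directions, where $\sum r_m=O(d)$. Linear feedback of a related kind appears in \cite{ALS} and \cite{OAI}. The remaining error is chosen so that it does not increase the norm to first order, and therefore the errors add up in squares.

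\medskip
By Facts 1 and 2 we may assume that $p>2$, that $p/\eps\le d$, and that $d$ exceeds a suitable absolute constant. Let $E\subset\ell_p^N$ be the given subspace. Put $K=C_0/\eps$, where the absolute constant $C_0\ge1$ is fixed in Section~\ref{secloop}. Add one more coordinate and set
\[
x_0=\sqrt{Kpd}\,e_{N+1},\qquad X=x_0+E\subset\ell_p^{N+1},\qquad f(x)=\|x\|^2 .
\]
Then $f\ge Kpd$ on $X$. The function $f$ is convex, and H\"older's inequality gives $f''(x)[y,y]\le2(p-1)\|y\|^2$. Hence
\begin{equation}\label{smooth}
f(x+y)\le f(x)+f'(x)y+p\|y\|^2\qquad(x\in X,\ y\in E).
\end{equation}
Let $x,x'\in X$ and $b=x'-x$. By convexity, $2f(x'+3y)\le f(x+6y)+f(x'+b)$. By \eqref{smooth}, $f(x'+b)+f(x)\le2f(x')+2p\|b\|^2$. Together these give
\begin{equation}\label{move}
f(x'+3y)-f(x')\le\tfrac12\big(f(x+6y)-f(x)\big)+p\|x'-x\|^2 .
\end{equation}

By John's theorem $E$ carries a Euclidean norm with $|y|\le\|y\|\le\sqrt d\,|y|$, and we use it to identify $E$ with $\R^d$. We write $\Sigma(U)=\sum_{v\in U}vv^\top$, and $|y|_A=(y^\top Ay)^{1/2}$ for a positive definite matrix $A$.

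\medskip
Two lemmas are needed. The first deals with polynomially many vectors, and its proof is deferred to Section~\ref{secloop}.

\begin{lemma}\label{loop}
Let $x\in X$, and let $F\subset G\subset E$ be subspaces with $\dim G-\dim F=r$. Suppose that $u_1,\dots,u_n\in G$ have norm at most $3$ and sum $0$, and that $n\le d^{28}$. After reordering the $u_i$, there are $z_0,\dots,z_n\in G$ with $z_0=z_n=0$ such that, for all $i$,
\[
z_i-(u_1+\dots+u_i)\in F,\qquad \|z_i\|=O(d),\qquad f(x+6z_i)\le f(x)+2Kpr.
\]
\end{lemma}

The second allows any number of vectors and perturbed rates, at the price of a polynomial error.

\begin{lemma}\label{track}
Let $A$ be positive definite, and let $L\subset\R^d$ satisfy $|v|_{A^{-1}}\le2$ for all $v\in L$. Let $\psi:[0,1]\to\R^d$ be continuous and piecewise linear, with $\psi(0)=\psi(1)=0$ and $|\psi'|_A\le\frac1{4d}$. Put $\lambda_v(t)=t+\langle\psi(t),v\rangle$. Then there are times $\tau_v\in(0,1]$ such that, with $c_v(t)=\mathbf 1[\tau_v\le t]-\lambda_v(t)$, the quantities
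\[
\Big|\sum_{v\in L}c_v(t)\Big|,\qquad \Big|\sum_{v\in L}c_v(t)v\Big|_{A^{-1}},\qquad
\Big\|A^{-1/2}\sum_{v\in L}c_v(t)vv^\top A^{-1/2}\Big\|_{\rm op}
\]
are $O(d^3)$ for all $t$.
\end{lemma}

\begin{proof}
Replacing $v$ by $A^{-1/2}v$ and $\psi$ by $A^{1/2}\psi$, we may assume $A=I$. The vectors $\hat v=(1,v,vv^\top)$ have Euclidean length at most $5$ and lie in dimension $D\le3d^2$. For each of the $2d$ colours $i=(k,\pm)$, $1\le k\le d$, define from the $k$th coordinates of $v$ and $\psi$
\[
\pi_i(v)=\frac{1\pm v(k)/2}{2d},\qquad \sigma_i(t)=t\pm2d\,\psi(t)(k).
\]
The numbers $\pi_i(v)$ are nonnegative and sum to $1$ over $i$. Each $\sigma_i$ increases strictly from $0$ to $1$, and $\lambda_v=\sum_i\pi_i(v)\sigma_i$.

Consider the polytope of all fractional colourings with the same sums $\sum_v\pi_i(v)\hat v$. At a vertex, all but $2dD$ vectors have a single colour. Colour the exceptional ones arbitrarily. If colour $i$ now has $n_i$ vectors, whose lifts sum to $\hat s_i$, then
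\[
\sum_v\lambda_v(t)\hat v=\sum_i\sigma_i(t)\hat s_i+O(dD).
\]
Order colour $i$ by applying Fact 1 to the vectors $\hat v-\hat s_i/n_i$, and give its $j$th vector the time $\sigma_i^{-1}(j/n_i)$. The lifts of colour $i$ placed by time $t$ sum to $\sigma_i(t)\hat s_i+O(D)$. Adding over the colours gives $\sum_vc_v(t)\hat v=O(dD)$.
\end{proof}

\noindent
{\bf The classes.} Put $q=d^7$ and $\delta=q^{-10}$. We define sets $V=V_0\supset V_1\supset\cdots$. Given $V_m$, let $r_m$ be the number of eigenvalues of $q^{-m}\Sigma(V_m)$ in $[\delta^2,\delta^{-2}]$, and let
\[
A_m=q^{-m-1}\Sigma(V_m)+\delta^2I .
\]
Call $m$ \emph{active} if $m=0$ or $r_m>0$. If $m$ is not active, let $V_{m+1}=V_m$. If it is, start with $U=V_m$, and as long as some $v\in U$ satisfies
\[
v^\top\big(q^{-m-2}\Sigma(U)+\delta^2I\big)^{-1}v>1,
\]
delete it from $U$. The final set is $V_{m+1}$, and the $m$th class is $L_m=V_m\setminus V_{m+1}$. Clearly $A_{m+1}\preceq A_m$. We claim that
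\begin{equation}\label{classes}
\sum_mr_m\le41d,\qquad \#L_m\le q^{m+3},\qquad |v|_{A_m^{-1}}^2\le3\quad(m\ge1,\ v\in V_m).
\end{equation}

The $k$th largest eigenvalue of $q^{-m}\Sigma(V_m)$ drops by a factor of at least $q$ at each step, so it lies in $[q^{-20},q^{20}]$ at most $41$ times. This is the first claim.

For the second, put $\tau=q^{m+2}$ and consider
\[
\log\det(\Sigma(U)+\tau\delta^2I)-\log\det(\Sigma(U)+4\tau I).
\]
This quantity lies in $[-d\log(4/\delta^2),0]$. A deletion lowers the first determinant's logarithm by at least $1/\tau$, and the second's by at most $1/(2\tau)$. Hence $\#L_m\le2\tau d\log(4/\delta^2)\le q^{m+3}$.

For the third, let $l$ be the last active index below $m$. Then $V_m=V_{l+1}$ and $|v|_{A_{l+1}^{-1}}\le1$, which suffices if $m=l+1$. Otherwise $l+1,\dots,m-1$ are not active. An eigenvalue of $q^{-l-1}\Sigma(V_m)$ is then either below $\delta^2$, or remains above $\delta^{-2}$ through step $m-1$. In the first case the corresponding eigenvalues of $A_{l+1}$ and $A_m$ lie in $[\delta^2,2\delta^2]$. In the second, that of $A_m$ is at least $1$. So $|v|^2_{A_m^{-1}}\le2|v|^2_{A_{l+1}^{-1}}+|v|^2\le3$.

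Let $M$ be the last active index, and put $L_\infty=V_{M+1}$. No eigenvalue of $q^{-M-1}\Sigma(L_\infty)$ exceeds $\delta^{-2}$, since it would later enter $[\delta^2,\delta^{-2}]$. Therefore $A_{M+1}\preceq2\delta^2I$, and $|v|\le3\delta$ for $v\in L_\infty$.

\medskip\noindent
{\bf Placing the classes.} An \emph{$m$-window} is an interval $[(j-1)q^{-m},jq^{-m}]$ in $[0,1]$. From now on, sums over indices run over the active ones. For each active $m$ in increasing order, we choose times $\tau_v$ for $v\in L_m$, and continuous functions $\phi_m,\chi_m:[0,1]\to\R^d$ vanishing at $0$ and $1$. The function $\phi_m$ will be linear on $m$-windows and $\chi_m$ on $(m+4)$-windows, with
\begin{equation}\label{rates}
|\phi_m'|_{A_m}\le d^{-3},\qquad |\chi_m'|_{A_m}\le d^{-3}.
\end{equation}
Define
\begin{gather*}
\psi_m=\sum_{l<m}\phi_l+\sum_{l\le m-4}\chi_l,\qquad y_m(t)=t\,s(L_m)+\Sigma(L_m)\psi_m(t),\\
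s_m(t)=s(\{v\in L_m:\tau_v\le t\}),\\
\zeta_m=s_m-y_m+\Sigma(V_{m+1})\phi_m+\Sigma(V_{m+4})\chi_m,\qquad
x_m=x_0+\sum_{\substack{l<m\\ 5\mid m-l}}\zeta_l .
\end{gather*}
(For $m=0$ the last function is the constant $x_0$.) The functions $\psi_m$, $y_m$ and $x_m$ depend only on earlier choices, and $y_m$ is linear on $m$-windows. There are $O(d)$ active indices, so \eqref{rates} gives $|\psi_m'|_{A_m}=O(d^{-2})\le\frac1{4d}$. The next lemma is proved in Section~\ref{secplace}.

\begin{lemma}\label{place}
These choices can be made so that, for each active $m$:
\begin{enumerate}
\item[(a)] the times $\tau_v$, $v\in L_m$, are distinct points of $q^{-m-5}\Z\setminus q^{-m-4}\Z$;
\item[(b)] $\|\zeta_m\|=O(d)$, and between its jumps $\|\zeta_m'\|=O(dq^{m+4})$;
\item[(c)] $f(x_m(t)+\zeta_m(t))\le f(x_m(t))+O(Kp(r_m+1))$ for all $t$.
\end{enumerate}
\end{lemma}

Finally, place $L_\infty$ by Lemma~\ref{track}, with $A=A_{M+1}$ and $\psi=\psi_\infty:=\sum_l(\phi_l+\chi_l)$. Define $s_\infty$ and $y_\infty$ as above. Then $\|s_\infty-y_\infty\|=O(d^4\delta)\le1$. Since $s(V)=0$, collecting the terms with $\phi_m$ and $\chi_m$ gives
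\[
y_\infty+\sum_my_m=\sum_m\big(\Sigma(V_{m+1})\phi_m+\Sigma(V_{m+4})\chi_m\big).
\]
Consequently,
\[
\sum_{v\in V:\ \tau_v\le t}v=s_\infty(t)-y_\infty(t)+\sum_m\zeta_m(t).
\]
Sum (c) over one residue class modulo $5$. By \eqref{classes}, the sum $\zeta$ of the $\zeta_m(t)$ in that class satisfies $\|\zeta\|^2\le f(x_0+\zeta)=O(Kpd)$. So the left side above has norm $O(\sqrt{Kpd})$ for every $t$.

Order $V$ by time, breaking ties arbitrarily. By (a), at most one vector outside $L_\infty$ has a given time. By the first estimate of Lemma~\ref{track} and the continuity of the $\lambda_v$, at most $O(d^3)$ vectors of $L_\infty$ share a time, and each has norm at most $3\delta\sqrt d$. Ties therefore change a partial sum by at most $2$. \qed

\section{Proof of Theorem~\ref{lower}}\label{seclower}

For any $u_1,\dots,u_h\in B$ we have
\begin{equation}\label{signs}
T(B)\ge\frac12\min\|\pm u_1\pm\dots\pm u_h\|.
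\end{equation}
This follows from the construction used for $\ell_1$ in \cite{ABG}. Add to the $u_i$ a total of $2k\ge h$ copies of $-\frac1{2k}\sum u_i$. A $k$-element subset contains between $k-h$ and $k$ of the copies, so its sum is within $h^2/(2k)$ of some $\frac12\sum\pm u_i$. Now let $k\to\infty$.

Let $a$ be uniformly distributed in $\{-1,1\}^d$. We use the standard lower bound for the binomial tail: for $x\in\{-1,1\}^d$,
\begin{equation}\label{tail}
\mathbb P\big(|\langle a,x\rangle|\ge c\sqrt{td}\,\big)\ge e^{-t}\qquad(1\le t\le d).
\end{equation}
The norm $\|x\|=(\mathbb E|\langle a,x\rangle|^p)^{1/p}$ is that of a subspace of $\ell_p^{2^d}$, and $\|e_i\|=1$. Taking $t=p$ shows that every $\sum\pm e_i$ has norm at least $c\sqrt{pd}/e$, and \eqref{signs} applies. \qed

\section{Polytopes, proof of Theorem~\ref{poly}}

Write $B=\{x:|\langle a_j,x\rangle|\le1,\ j\le N\}$. If $\log N<2$, then $d\le7$ and Fact 1 suffices. Otherwise put $p=\log N$. The norm $(\sum_j|\langle a_j,x\rangle|^p)^{1/p}$ lies between $\|x\|$ and $e\|x\|$, so Theorem~\ref{main} gives the upper bound.

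For the lower bound, let the $a_j$ be $e_1,\dots,e_d$ and $N-d$ independent random sign vectors. Then $e_i\in B$. Put $t=\log(N/2d)$. By \eqref{tail}, a fixed sign vector has norm below $c\sqrt{td}$ with probability at most $(1-2d/N)^{N/2}\le e^{-d}$. As $2^de^{-d}<1$, for some choice of the $a_j$ no sign vector does. Apply \eqref{signs}. \qed

\section{The $\ell_p$ norms, proof of Theorem~\ref{ellp}}

For the upper bound we may assume $d\ge8$. If $p\le\log d$, use Theorem~\ref{main} with $\eps=\frac12$. If $p>\log d$, the norms of $\ell_p^d$ and $\ell_{\log d}^d$ differ by a factor of at most $e$, and the previous case applies.

For the lower bound, take a Hadamard matrix of order $h$, where $d/2<h\le d$. Let $u_1,\dots,u_h$ be its columns multiplied by $h^{-1/p}$ and padded with zeros. They lie in $B_p^d$, and
\[
\Big\|\sum\pm u_i\Big\|_p\ge h^{1/p-1/2}\Big\|\sum\pm u_i\Big\|_2=\sqrt h .
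\]
By \eqref{signs}, $T(B_p^d)\ge\sqrt{d/8}$. \qed

\section{Proof of Lemma~\ref{place}}\label{secplace}

We use the notation of Section~\ref{secmain}. Fix an active $m$ and assume that the earlier classes have been placed. Write $r=r_m$, $A=A_m$ and $t_j=jq^{-m}$. Decompose $E=E_-\oplus E_0\oplus E_+$ according to whether the eigenvalues of $q^{-m}\Sigma(V_m)$ lie below, in, or above $[\delta^2,\delta^{-2}]$. Let $\Pi_-,\Pi_0,\Pi_+$ be the orthogonal projections. Then $\dim E_0=r$ and
\begin{equation}\label{tiny}
|\Pi_-v|\le3\delta\qquad(v\in V_m).
\end{equation}
This follows from \eqref{classes} if $m\ge1$, and from $vv^\top\preceq\Sigma(V)$ if $m=0$.

The function $x_m$ involves only indices $l\le m-5$. By (a), it jumps only at the points $t_j$, and by at most one vector at each. By (b), its continuous variation on an $m$-window is $O(d/q)$. Thus
\begin{equation}\label{slow}
\|x_m(t)-x_m(t_{j-1})\|\le2,\quad \|x_m(t)-x_m(t_j)\|\le2\qquad(t_{j-1}\le t\le t_j).
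\end{equation}

\medskip\noindent
{\bf Step 1: distributing $L_m$ among the $m$-windows.} We choose $\phi_m$ and assign at most $4q^3$ vectors to each window. Put
\[
g_j=s(\text{vectors in the first $j$ windows})-y_m(t_j)+\Sigma(V_{m+1})\phi_m(t_j).
\]
We also find vectors $\xi_j$ such that
\begin{gather}
\|\xi_j\|\le r,\qquad f(x_m(t_j)+6\xi_j)\le f(x_m(t_j))+36pr,\label{xi}\\
|g_j-\xi_j|=O(q^3),\qquad |(I-\Pi_+)(g_j-\xi_j)|=O(q^3\delta).\label{gj}
\end{gather}
For $t_j\in\{0,1\}$ we have $g_j=0$ and take $\xi_j=0$. If $m=0$, this and $\phi_0=0$ are all we need.

Let $m\ge1$. Lemma~\ref{track}, applied to $L_m$, $A$ and $\psi_m$, gives provisional times. Note that $\frac12\le\lambda_v'\le\frac32$. Put $h=d^4q^{-m-1}$, so that $2h<q^{-m}$. For $0<t_j<1$, let $U$ and $W$ be the sets of vectors with provisional time in $(0,t_j-h]$ and in $(t_j-h,t_j+h]$. The sets $W$ for different $j$ are disjoint. We shall decide, for each vector of $W$, on which of the two windows meeting at $t_j$ it goes. Vectors in none of these sets stay in their provisional window. An interval of length $2q^{-m}$ contains at most $3q^{-m}\#L_m+O(d^3)\le4q^3$ provisional times. This bounds $\#W$ and the number of vectors in a window.

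Let $\Delta=y_m(t_j)-s(U)-\frac12s(W)$. By Lemma~\ref{track}, up to an error $O(d^3)$ in the norm $|.|_{A^{-1}}$, it equals
\[
\Sigma(L_m)\big(\psi_m(t_j)-\tfrac12\psi_m(t_j-h)-\tfrac12\psi_m(t_j+h)\big).
\]
Since $\Sigma(L_m)\preceq q^{m+1}A$, this vector has $|.|_{A^{-1}}$-norm at most $q^{m+1}h/(4d)$. So $|\Delta|_{A^{-1}}=O(d^3)$. Lemma~\ref{track} also gives $\Sigma(W)\succeq h\Sigma(L_m)-O(d^3)A$. As $h\Sigma(V_m)+d^4\delta^2I=d^4A$, we get
\[
Q:=\Sigma(W)+h\Sigma(V_{m+1})+d^4\delta^2I\succeq\tfrac12d^4A .
\]
Hence $\kappa=Q^{-1}\Delta$ satisfies $|\kappa|_A\le2d^{-4}|\Delta|_{A^{-1}}=O(1/d)$. Define
\[
\phi_m(t_j)=h\kappa,\qquad \mu_v=\tfrac12+\langle\kappa,v\rangle\quad(v\in W).
\]
Then $\mu_v\in[0,1]$ by \eqref{classes}. Also $|\phi_m'|_A=O(hq^m/d)=O(d^{-4})$, as \eqref{rates} requires. The equation $Q\kappa=\Delta$ says that
\begin{equation}\label{exact}
s(U)+\sum_{v\in W}\mu_vv-y_m(t_j)+\Sigma(V_{m+1})\phi_m(t_j)=-d^4\delta^2\kappa,
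\end{equation}
and the right side has length at most $d^4\delta$, because $A\succeq\delta^2I$.

Next we round, starting as in \cite{ABG} from a vertex $\mu'$ of the polytope
\[
\Big\{\mu'\in[0,1]^W:\ \Pi_0\sum_{v\in W}(\mu_v'-\mu_v)v=0\Big\}.
\]
At most $r$ coordinates of $\mu'$ are fractional. Round them one at a time to values $\omega_v\in\{0,1\}$. At each step choose the direction in which the linear term in \eqref{smooth} is nonpositive, at the current value of $x_m(t_j)+6\sum(\omega_v-\mu_v')v$. For the other coordinates let $\omega_v=\mu_v'$. Then $\xi_j=\sum_{v\in W}(\omega_v-\mu_v')v$ satisfies \eqref{xi}. Put $v$ before $t_j$ if $\omega_v=1$, and after it otherwise. By \eqref{exact},
\[
g_j-\xi_j=\sum_{v\in W}(\mu_v'-\mu_v)v-d^4\delta^2\kappa ,
\]
and \eqref{gj} follows from \eqref{tiny}.

\medskip\noindent
{\bf Step 2: ordering a window.} Consider the window $[t_{j-1},t_j]$. Pad its vectors with zeros to a list $v_1,\dots,v_n$, where $n=q^4=d^{28}$, and let $\bar v$ be their average. Apply Lemma~\ref{loop} with
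\[
x=x_m(t_{j-1}),\quad F=E_+,\quad G=E_0\oplus E_+,\quad u_i=(I-\Pi_-)(v_i-\bar v).
\]
This reorders the $v_i$ and gives $z_0,\dots,z_n$.

The window consists of $n$ windows of level $m+4$, which we call \emph{slots}. Let $\tilde s$ be the continuous function that starts at $0$ and increases linearly by $v_i$ on the $i$th slot, in every window. Put $g=\tilde s-y_m+\Sigma(V_{m+1})\phi_m$. Both $y_m$ and $\phi_m$ are linear on the window, so at the end of the $i$th slot
\[
g=(1-\tfrac in)g_{j-1}+\tfrac in g_j+\sum_{k\le i}(v_k-\bar v).
\]
At the same point define
\[
a=(1-\tfrac in)\xi_{j-1}+\tfrac in\xi_j+z_i .
\]
By \eqref{tiny}, \eqref{gj} and Lemma~\ref{loop}, we have $|a-g|=O(q^3)\le q^4$ and $|(I-\Pi_+)(a-g)|=O(q^4\delta)$. Let $\chi_m$ at this point be the vector of $E_+$ with
\[
\Sigma(V_m)\chi_m=\Pi_+(a-g).
\]
Extend $a$ and $\chi_m$ linearly to the slots. Since $z_0=z_n=0$, the definitions on adjacent windows agree, and $\chi_m(0)=\chi_m(1)=0$.

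The eigenvalues of $\Sigma(V_m)$ on $E_+$ exceed $q^m\delta^{-2}$. Therefore $|\chi_m|\le q^{4-m}\delta^2$ and $|\chi_m|_A\le q^{4-m}\delta$. It follows that $|\chi_m'|_A\le2q^8\delta\le d^{-3}$, which completes \eqref{rates}. Moreover $\#(V_m\setminus V_{m+4})\le2q^{m+6}$, so
\[
|(\Sigma(V_m)-\Sigma(V_{m+4}))\chi_m|\le2q^{10}\delta^2=2\delta .
\]
Thus at the ends of the slots, and by linearity at all times,
\begin{equation}\label{approx}
\|g+\Sigma(V_{m+4})\chi_m-a\|\le1/q .
\end{equation}

\medskip\noindent
{\bf Step 3: choosing the times.} Let $\theta\in[0,1]$ denote the relative position in the $i$th slot, and keep $x=x_m(t_{j-1})$. Unless $v_i$ is a padding zero, place it at $\theta_0=1/q$ if $f'(x)v_i\le0$, and at $\theta_0=1-1/q$ otherwise. This gives (a). On the slot,
\[
s_m-\tilde s=(\mathbf 1[\theta\ge\theta_0]-\theta)v_i .
\]
The coefficient lies in $[-1/q,1]$ in the first case and in $[-1,1/q]$ in the second. So $s_m-\tilde s$ is within $1/q$ of a vector $b\in E$ with $\|b\|\le1$ and $f'(x)b\le0$. By \eqref{smooth}, $f(x+6b)\le f(x)+36p$.

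Now $\zeta_m=(g+\Sigma(V_{m+4})\chi_m)+(s_m-\tilde s)$. The first summand is linear on each slot and has norm $O(d)$, which proves (b). By \eqref{approx},
\[
\zeta_m(t)=\xi+z+b+\eta,\qquad\|\eta\|\le2/q,
\]
where $\xi$ lies between $\xi_{j-1}$ and $\xi_j$, and $z$ lies between $z_{i-1}$ and $z_i$.

Let $x'=x_m(t)$, and let $y$ be any of $\xi_{j-1},\xi_j,z_{i-1},z_i,b$. By \eqref{slow}, \eqref{xi} and Lemma~\ref{loop}, there is $x''\in X$ with $\|x''-x'\|\le2$ and $f(x''+6y)\le f(x'')+36Kp(r+1)$. So \eqref{move} gives
\[
f(x'+3y)\le f(x')+O(Kp(r+1)).
\]
The point $x'+\xi+z+b$ is a convex combination of these five points $x'+3y$, and hence satisfies the same bound. Its norm is $O(d^2)$ by (b), so adding $\eta$ changes $f$ by $O(d^2/q)\le1$. This proves (c). \qed

\section{Proof of Lemma~\ref{loop}}\label{secloop}

If $r=0$, take $z_i=0$. Let $r\ge1$. In this section subscripts $j$ denote coordinates in $\ell_p^{N+1}$. We first choose a Euclidean structure by a variant of Lewis's change of density \cite{Lew}.

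Fix a vector $\al$ with positive coordinates, $\al_j\ge|x_j|/\|x\|$ and $\|\al\|^p\le2$. For a nonnegative vector $b$ with $\|b\|_{p/(p-2)}\le1$, put
\[
w_j=\al_j^{p-2}+b_j,\qquad |z|_w^2=\sum_jw_jz_j^2 .
\]
By H\"older's inequality, $|z|_w^2\le3\|z\|^2$. Let $H$ be the $w$-orthogonal complement of $F$ in $G$. Let $\sigma_j^2$ be the sum of the squares of the $j$th coordinates of a $w$-orthonormal basis of $H$. Then $\sum w_j\sigma_j^2=r$, and $|z_j|\le\sigma_j|z|_w$ for $z\in H$.

Fix bases of $G$ and $F$, and choose $b$ to maximize the ratio of their Gram determinants. The derivative of the logarithm of this ratio with respect to $b_j$ is $\sigma_j^2$. So $b$ maximizes the linear function $b'\mapsto\sum b_j'\sigma_j^2$ among admissible $b'$. By the equality case of H\"older's inequality,
\[
b_j=\be_j^{p-2},\ \text{ where }\be=\sigma/\|\sigma\|,\qquad\text{and}\qquad\|\sigma\|^2=\sum_jb_j\sigma_j^2\le r .
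\]
For real $k\in[2,p]$ we have $\al_j^{p-k}\be_j^{k-2}\le w_j$, and hence $\al_j^{p-k}\sigma_j^{k-2}\le r^{k/2-1}w_j$. Define
\[
\|z\|_{(k)}=\Big(\sum_j\al_j^{p-k}|z_j|^k\Big)^{1/k},
\]
so that $\|z\|_{(p)}=\|z\|$. Let $\gamma$ be a standard Gaussian vector in $(H,|.|_w)$. As $\mathbb E|\gamma_j|^k\le k^{k/2}\sigma_j^k$, we obtain
\begin{equation}\label{moments}
\|z\|_{(k)}\le r^{1/2-1/k}|z|_w\quad(z\in H),\qquad \mathbb E\|\gamma\|_{(k)}\le\sqrt{kr}.
\end{equation}

Let $J$ consist of $p$ and the integers in $[2,p)$. The $w$-orthogonal projections of the $u_i$ onto $H$ sum to zero and have $|.|_w$-norm at most $6$. We order them, and call their partial sums $Y_0,\dots,Y_n$.

\smallskip
{\bf Case 1:} $r\le\sqrt{d/p}$. Fact 2 gives an order with $|Y_i|_w=O(\sqrt r)$. By \eqref{moments}, $\|Y_i\|_{(k)}=O(r^{1-1/k})$ for $k\in J$.

\smallskip
{\bf Case 2:} $r>\sqrt{d/p}$. Then $r\ge d^{\eps/2}$. By \eqref{moments} and Gaussian concentration, for each $k\in J$ the inequality
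\[
\|\gamma\|_{(k)}\le\sqrt{kr}+r^{1/2-1/k}\sqrt{60\log d}
\]
fails with probability at most $d^{-30}$. All of them hold with probability at least $1-d^{-29}\ge1-\frac1{2n}$. Since $\log d\le\frac2\eps\log r\le\frac k\eps r^{2/k}$, the right side is $O(\sqrt{kr/\eps})$. Fact 3 gives an order with $\|Y_i\|_{(k)}=O(\sqrt{kr/\eps})$ for $k\in J$.

\smallskip
In either case, rotate the order cyclically so that it starts just after an index maximizing $f'(x)Y_i$. This is the classical device of the cycle lemma. Let $z_i$ be the new partial sums of the projections. Then $z_0=z_n=0$, and $z_i-(u_1+\dots+u_i)\in F$ in the new order. Each $z_i$ is a difference of two of the old partial sums, and $f'(x)z_i\le0$. So there is $\Lambda=C/\sqrt\eps$ such that each $z=6z_i$ satisfies, for $k\in J$,
\[
\|z\|_{(k)}\le\Lambda r^{1-1/k}\ \text{ in Case 1},\qquad \|z\|_{(k)}\le\Lambda\sqrt{kr}\ \text{ in Case 2}.
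\]
Taking $k=p$ and using $p/\eps\le d$, we get $\|z_i\|=O(d)$. We now fix $C_0$ by setting $K=120\Lambda^2$.

It remains to estimate $f(x+z)$. For real $u,v$,
\[
|u+v|^p\le|u|^p+p|u|^{p-2}uv+\sum_{2\le k<p}\frac{p^k}{k!}|u|^{p-k}|v|^k+2|v|^p ,
\]
where the sum is over integers. This is Taylor's formula of order $l=\lceil p\rceil-1$. Indeed, the $l$th derivative of $|u|^p$ is H\"older continuous with exponent $p-l$ and constant $2p(p-1)\cdots(p-l+1)$, and $l$ integrations give the last term. Apply it to each coordinate of $x$ and $z$. The linear terms have a nonpositive sum. With $\nu_k=p\|z\|_{(k)}/\|x\|$ and $k!\ge(k/e)^k$, we obtain
\begin{equation}\label{taylor}
\frac{\|x+z\|^p}{\|x\|^p}\le1+2\sum_{k\in J}\Big(\frac{e\nu_k}k\Big)^k .
\end{equation}

Put $\theta=p\Lambda\sqrt r/\|x\|$. In Case 1, the bound $\|x\|^2\ge Kpd$ gives $\theta\sqrt r\le1$. Hence $\nu_k^k\le\theta^2(\theta\sqrt r)^{k-2}\le\theta^2$, and the right side of \eqref{taylor} is at most $1+10\theta^2$.

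In Case 2 we have $\nu_k\le\theta\sqrt k$. For $y\ge0$ and $k\ge2$, $(y/k)^{k/2}\le e^y-1$, as one sees by treating $y\le k$ and $y>k$ separately. So the $k$th term in \eqref{taylor} is at most $2^{-k}(e^{30\theta^2}-1)$.

In both cases the right side of \eqref{taylor} is at most $e^{60\theta^2}$. Since $f(x)\ge Kpd\ge Kpr$,
\[
f(x+z)\le f(x)e^{120\theta^2/p}=f(x)e^{Kpr/f(x)}\le f(x)+2Kpr. \qed
\]

\medskip\noindent
{\bf Remark 2.} For $p>2$, the preprint \cite{OAI} enters only in Case 1. The argument of Case 2 works for every $r$ if $1/\eps$ is replaced by $\log d$. So Facts 1 and 3 alone give $S(B)=O(\sqrt{pd\log d})$ for every $d$-dimensional subspace of $\ell_p^N$ with $p>2$, and in particular $S(B_\infty^d)=O(\sqrt d\log d)$.

\begin{thebibliography}{99}

\bibitem{ALS} R. Alweiss, Y. P. Liu and M. Sawhney, Discrepancy minimization via a self-balancing walk. Proc. 53rd ACM STOC (2021), 14--20.

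\bibitem{ABG} G. Ambrus, I. B\'ar\'any and V. Grinberg, Small subset sums. Linear Algebra Appl. 499 (2016), 66--78.

\bibitem{Ban} W. Banaszczyk, On series of signed vectors and their rearrangements. Random Structures Algorithms 40 (2012), 301--316.

\bibitem{Cho} S. Chobanyan, Convergence a.s. of rearranged random series in Banach space and associated inequalities. In: Probability in Banach Spaces 9, Birkh\"auser, 1994, 3--29.

\bibitem{GS} V. S. Grinberg and S. V. Sevastyanov, Value of the Steinitz constant. Funct. Anal. Appl. 14 (1980), 125--126.

\bibitem{Hol} L. Hollom, Proving the Koml\'os conjecture slowly. arXiv:2611.03427 (2026).

\bibitem{Lew} D. R. Lewis, Finite dimensional subspaces of $L_p$. Studia Math. 63 (1978), 207--212.

\bibitem{OAI} OpenAI, The Euclidean Steinitz--Bergstr\"om theorem. Preprint with a Lean formalization, September 2026, \texttt{github.com/openai/math}.

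\bibitem{Pin} D. Pinasco, Small subset sums in Euclidean space: the sharp constant and its extremal families. arXiv:2611.39059 (2026).

\bibitem{Spe} J. Spencer, Balancing vectors in the max norm. Combinatorica 6 (1986), 55--65.

\end{thebibliography}

\end{document}
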